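# Every pattern of projective separation is consistent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a cardinal-preserving generic extension of $L$ in which both $\mathbf\Sigma^1_n$ and $\mathbf\Pi^1_n$ have the separation property for every $n\ge3$. More generally, separation can be made to hold or fail at will on each side of each level $n\ge 3$, at all levels simultaneously. The set of levels at which $\mathbf\Sigma^1_n$-reduction and $\mathbf\Sigma^1_n$-uniformization hold can be prescribed at the same time, subject only to the classical implications. No large cardinals are used.

## 1. Introduction

Reals are elements of $\mathbb R=2^\omega$. Pointclasses are boldface unless we say otherwise. For a projective class $\Gamma$ with dual $\check\Gamma$:

- $\mathrm{Sep}(\Gamma)$ says that disjoint $\Gamma$ sets can be separated by a set in $\Gamma\cap\check\Gamma$.
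- $\mathrm{Red}(\Gamma)$ says that any two $\Gamma$ sets have disjoint $\Gamma$ subsets with the same union.
- $\mathrm{Unif}(\Gamma)$ says that every $\Gamma$ relation contains a function with the same domain and with graph in $\Gamma$.

Classically (see [Ke, §22.C]),
$$\mathrm{Unif}(\Gamma)\ \Rightarrow\ \mathrm{Red}(\Gamma)\ \Rightarrow\ \mathrm{Sep}(\check\Gamma)\wedge\neg\mathrm{Sep}(\Gamma).\tag{C}$$

At the first two levels, ZFC proves that exactly one side has separation. The same holds at every level under $V=L$ [Ad] and under projective determinacy [AM, Ma]. Under full determinacy it holds for every nonselfdual Wadge class [VW, St2]. The question is what else can happen.

### Previous results

Sami's thesis records an announcement of Harrington: at any fixed level $n\ge3$, each of the four separation patterns can be forced over $L$, and separation can also fail on both sides of all these levels. According to Kanovei and Lyubetsky [KL1, footnote 1], Harrington's notes contain no model with separation on both sides for sets of reals, and they state the global failure only as a belief. The following results have been proved.

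- $\mathrm{Sep}(\mathbf\Pi^1_3)$ can hold while $\mathrm{Red}(\mathbf\Sigma^1_3)$ fails (Harrington; see [KL1]).
- At one given level, separation can fail on both sides [KL2].
- At one given level, lightface separation *for sets of integers* can hold on both sides [KL3].
- $\mathrm{Sep}(\mathbf\Sigma^1_3)$ can be forced over $L$ [H1], also with $\mathrm{Red}(\mathbf\Pi^1_3)$ failing [H2].
- $\mathrm{Unif}(\mathbf\Sigma^1_3)$ can hold while lightface $\Sigma^1_4$-uniformization fails [H3].
- Most recently, Hoffelner [H4] forced $\mathrm{Sep}(\Sigma^1_n(a))$ over $L$ for all $n\ge3$ and all reals $a$. He also forced $\mathrm{Unif}(\Pi^1_n)$ for any one given $n\geq 3$.

Whether a projective class and its dual can both have separation for sets of reals has remained open, even at the third level [H2, Question 3].

### New results

By (C), there are six possible configurations of separation and reduction at a level. Five of them can be prescribed freely.

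**Theorem 1.** *Assume $V=L$, and assign to each $n\ge3$ a row of the following table. There is a cardinal-preserving set-generic extension in which every level $n\ge3$ behaves as its row prescribes.*

| Row | $\mathrm{Sep}(\mathbf\Sigma^1_n)$ | $\mathrm{Sep}(\mathbf\Pi^1_n)$ | $\mathrm{Red}(\mathbf\Sigma^1_n)$ | $\mathrm{Red}(\mathbf\Pi^1_n)$ |
|---|---|---|---|---|
| 1 | yes | yes | no | no |
| 2 | yes | no | no | no |
| 3 | no | yes | no | no |
| 4 | no | no | no | no |
| 5 | no | yes | yes, even $\mathrm{Unif}(\mathbf\Sigma^1_n)$ | no |

**Corollary 2.** *Suppose ZFC is consistent.*

1. *It is consistent that both $\mathbf\Sigma^1_n$ and $\mathbf\Pi^1_n$ have separation for all $n\ge3$.*
2. *It is consistent that neither has separation for any $n\ge3$.*
3. *ZFC proves no nontrivial Boolean relation among the statements $\mathrm{Sep}(\mathbf\Sigma^1_n)$ and $\mathrm{Sep}(\mathbf\Pi^1_n)$, $n\ge3$.*

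This proves all of Harrington's announcement and answers the boldface form of [H2, Question 3]. We make no claim about lightface separation, so the lightface results of [H4] are not subsumed. A further $\sigma$-closed collapse of the continuum gives any of the patterns together with CH.

The sixth configuration, $\mathrm{Red}(\mathbf\Pi^1_n)$, cannot be added to the table. This follows from the next observation, which may be folklore.

**Proposition 3 (ZFC).** $\mathrm{Red}(\mathbf\Pi^1_n)$ *implies* $\neg\mathrm{Sep}(\mathbf\Sigma^1_{n+1})$.

*Proof.* Let $U_0,U_1\subseteq\mathbb R^2$ be a universal pair of $\mathbf\Sigma^1_{n+1}$ sets, with $U_i=\{z:\exists t\,(z,t)\in B_i\}$ and $B_i\in\mathbf\Pi^1_n$. Let $D_0,D_1$ reduce the two sets $\{(z,t_0,t_1):(z,t_i)\in B_i\}$. The $\mathbf\Sigma^1_{n+1}$ sets
$$E_i=\{z:\exists t_i\,\forall t_{1-i}\ (z,t_0,t_1)\in D_i\}$$
are disjoint, and $U_i\setminus U_{1-i}\subseteq E_i$. A $\mathbf\Delta^1_{n+1}$ separator would therefore be universal for $\mathbf\Delta^1_{n+1}$, which is impossible by diagonalization. ∎

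### The method

At each level $n$ we build a $\Sigma^1_n$ set $C_n$ into which information can be written. Two devices write into it.

A *selector* chooses witnesses for a relation, which yields $\mathrm{Sep}(\mathbf\Pi^1_n)$. Selectors that always succeed would yield reduction and so destroy $\mathrm{Sep}(\mathbf\Sigma^1_n)$. We therefore allow a selector to *break*, that is, to give up at arbitrary points, once its relation is known not to be total.

A *test* writes down a separator for two $\mathbf\Sigma^1_n$ sets. It decides each real after forgetting the commitments made at level $n$ beyond a fixed base condition, except for the values of the selectors of that base. The interaction of tests with breakable selectors is the main new ingredient.

The coding in §2 is a variant of the almost disjoint coding of Jensen–Solovay [JS] and Harrington [Ha]. Obtaining $\Sigma$-separation by amalgamating two possible witnesses is an idea of Hoffelner [H1, H2]. Coding predicates defined by alternating quantifiers, and a recursive notion of possible witness, appear in [H4]. Lemma 3.3(b) plays the role of Steel's retagging lemma [St1].

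## 2. Marking reals

The ground model is $L$. We identify reals with subsets of $\omega$, and write $0,1,2,3$ for four distinct recursive reals. Fix a recursive enumeration $(\sigma_j)$ of $2^{<\omega}$ without repetitions, and put $S(d)=\{j:\sigma_j\subset d\}$. The sets $S(d)$ are almost disjoint and depend continuously on $d$.

**Lemma 2.1.** *There is an uncountable set $\Lambda\in L$ of reals, none eventually zero, which is $\Sigma^1_2$ in every $\omega_1$-preserving extension and has the following property. In any extension with no new reals, every uncountable family of pairwise disjoint injective $m$-tuples from $\Lambda$ is somewhere dense in $\mathbb R^m$.*

*Proof.* For $\xi<\omega_1$, let $\beta_\xi\ge\xi$ be least such that $L_{\beta_\xi}$ is a model of $\mathrm{ZFC}^-$ containing $\langle\lambda_\eta:\eta<\xi\rangle$. Let $\lambda_\xi$ be the $<_L$-least Cohen real over $L_{\beta_\xi}$. This recursion is $\Sigma_1$ over $L_{\omega_1}$, so $\Lambda=\{\lambda_\xi:\xi<\omega_1\}$ is $\Sigma^1_2$.

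Any closed nowhere dense set is coded in some $L_\xi$ with $\xi<\omega_1$. An injective tuple of reals $\lambda_\eta$ with $\eta\ge\xi$ is Cohen generic over $L_{\beta_\xi}$, so it avoids that set. All but countably many members of a disjoint family are such tuples. ∎

Let $D_0$ be the set of eventually zero reals, and let $D=D_0\cup\Lambda$. Recursively assign a clopen set $U(d)$ to each $d\in D_0$, so that each clopen set is assigned to a dense set of $d$. Put $U(d)=\mathbb R$ for $d\in\Lambda$. The following relation is $\Pi^1_2$:
$$\mathrm{Code}(a,\ell)\iff\forall d\in D\ \big(a\cap S(d)\text{ is finite}\leftrightarrow\ell\in U(d)\big).$$

A *frame* is a nonempty set $W\subseteq\omega_2$ of *nodes*. Each node $w$ carries a sequence $e_w\in W^\omega$ and a real code $f_w$ for a Borel function $\mathbb R^\omega\to\mathbb R$. A *subframe* is a subset closed under the sequences $e_w$, with the same data.

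Given reals $(a_w)_{w\in W}$, the *label* $\ell_w$ is the recursive join of $f_w$ and $\langle a_{e_w(k)}:k<\omega\rangle$. The *mark* of $w$ is the value of the function $f_w$ at that sequence. Labels depend continuously on the reals $a_v$. A node $w$ is *blank* if $e_w$ is constantly $w$ and $f_w$ is constantly $0$.

A member $r$ of the forcing $P_W$ assigns to finitely many nodes $w$ a *stem* $s_w\in2^{<\omega}$ and a finite *side set* $F_w\subseteq D$. At the other nodes both are taken to be empty. For $d\in F_w$ we require that the stems *guarantee* $\ell_w\in U(d)$, meaning that this holds for every family of reals extending the stems. A stronger condition extends the stems, enlarges the side sets, and puts no new element of $\bigcup_{d\in F_w}S(d)$ into the stem at $w$.

Write $G_W$ for the generic filter and $a_w$ for the union of its stems at $w$.

**Lemma 2.2.**

(a) *$P_W$ is ccc, and the reals $a_w$ are distinct. If $W'$ is a subframe, then $P_{W'}$ is a complete suborder with projection $r\mapsto r\restriction W'$, and $a_w\notin L[G_{W'}]$ for $w\notin W'$.*

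(b) *Any $P_W$-name for a real can be made the mark of one additional node.*

(c) *Suppose $W=W_0\cap W_1$ is a subframe of both $W_0$ and $W_1$. Conditions $r_i\in P_{W_i}$ with compatible restrictions to $W$ are compatible in $P_{W_0\cup W_1}$. Every real in $L[G_{W_0}]\cap L[G_{W_1}]$ lies in $L[G_W]$.*

*Proof.* (a) Conditions with equal stems on their common nodes are compatible, so the $\Delta$-system lemma gives the ccc. Labels of nodes in $W'$ depend only on $W'$. Hence $r\restriction W'$ is a condition, and any extension of it in $P_{W'}$, joined with the rest of $r$, extends $r$. Given $r$ and $w$, infinitely many numbers can be put into $a_w$ or kept out of it by changing only the coordinate $w$. This gives the remaining assertions.

(b) We have $r\in G_W$ if and only if each $a_w$ extends $s_w$ and $a_w\cap S(d)\subseteq|s_w|$ for all $d\in F_w$. Indeed, any such $r$ is compatible with all of $G_W$. By the ccc, every name for a real is therefore given by a Borel function of countably many $a_w$.

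(c) For compatibility, use a common extension on $W$ and use $r_i$ on $W_i\setminus W$. Now suppose that $r$ is in the generic filter and forces $\dot x_0=\dot x_1$, where $\dot x_i$ is a $P_{W_i}$-name. Any $r_0\le r\restriction W_0$ in $P_{W_0}$ with $r_0\restriction W\in G_W$ is compatible, below $r$, with every member of $G_{W_1}$. So if $r_0$ decides a bit of $\dot x_0$, it decides it correctly. This computes the real from $G_W$. ∎

**Lemma 2.3.** *Let $W$ be a frame in an extension of $L$ with no new reals. Then $P_W$ forces that $\exists a\,\mathrm{Code}(a,\ell)$ holds exactly when $\ell$ is a label. Consequently the set of marks is $\Sigma^1_3$.*

*Proof.* If $\ell_w\in U(d)$, then finite stems guarantee this, so by genericity $d$ enters $F_w$. If $\ell_w\notin U(d)$, then $d$ never enters $F_w$, and genericity and almost disjointness make $a_w\cap S(d)$ infinite. So $\mathrm{Code}(a_w,\ell_w)$ holds.

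Suppose some condition forces that $\mathrm{Code}(\dot a,\dot\ell)$ holds and that $\dot\ell$ is not a label. For each $d\in\Lambda$, choose a stronger condition $r_d$ and a number $k_d$ with $r_d\Vdash\dot a\cap S(d)\subseteq k_d$. Let $E_d$ consist of $d$ and all members of the side sets of $r_d$. Thin out to an uncountable $X\subseteq\Lambda$ on which:

- $k_d=k$ is constant;
- the supports of the $r_d$ form a $\Delta$-system with root $Y$, and the stems on $Y$ are constant;
- the sets $E_d$ form a $\Delta$-system with root $E$, and $E_d\setminus E\subseteq\Lambda$ is enumerated as $\vec d=(d^0,\dots,d^m)$, with $d^0=d$ and $m$ constant;
- for $w\in Y$, the sets $F_w^{r_d}\cap E$ and $\{i:d^i\in F_w^{r_d}\}$ are constant.

By Lemma 2.1, the tuples $\vec d$ are dense in some nonempty open set $O$. Fix $d\in X$ with $\vec d\in O$. Choose $r\le r_d$ and a clopen set $U$ such that $r\Vdash\dot\ell\notin U$ and the stems of $r$ guarantee $\ell_w\in U$ for all $w\in Y$.

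Choose $d^*\in D_0$ with $U(d^*)=U$. Take it so close to $d$ that $(d^*,d^1,\dots,d^m)\in O$, and that $S(d^*)$ and $S(d)$ agree below the lengths of all stems of $r$. Add $d^*$ to the side sets of $r$ on $Y$. The resulting condition forces that $\dot a\cap S(d^*)$ is infinite. Extend it to $r'$ forcing $j\in\dot a$ for some $j\in S(d^*)$ with $j\ge k$.

Now choose $e\in X$ with $\vec e$ so close to $(d^*,d^1,\dots,d^m)$ that the corresponding sets $S(\cdot)$ agree at $j$ and below the lengths of all stems of $r'$. Infinitely many $e$ qualify, so we can also arrange that the supports of $r_e$ and $r'$ meet only in $Y$.

On $Y$, the stems of $r'$ respect every restraint imposed by $r_e$. For members of $E$, and for $e^i$ with $i>0$, this follows from $r'\le r_d$. For $e^0$, the restraint of $d$ covers the passage from $r_d$ to $r$, and the restraint of $d^*$ covers the passage from $r$ to $r'$. Hence $r'$ and $r_e$ are compatible. But $j\in S(e)$, which contradicts $r_e\Vdash\dot a\cap S(e)\subseteq k$.

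Finally, a label determines its mark by evaluation of a Borel code, which is a $\Sigma^1_1$ operation on valid codes. ∎

## 3. The forcing

Fix the assignment of rows. Call a level *guarded* if it has row 1 or 3, *free* if it has row 2 or 4, and *strict* if it has row 5.

Fix recursive injections $(s,i,t)\mapsto\langle s,i,t\rangle$ from $\mathbb R\times2\times\mathbb R$ into $\mathbb R$, and $(u,x,y)\mapsto[u,x,y]$ from $\mathbb R^3$ into $\mathbb R$. Choose them with disjoint clopen ranges that omit $0$. Their values are called *tokens* and *entries*, respectively. An *entry of the node $v$* is a real $[a_v,x,y]$.

For $n\ge3$, a $\Pi^1_n$ formula always has the form $\forall y\,\neg\theta$, with $\theta$ a $\Pi^1_{n-1}$ formula.

### Diagrams

A *diagram* $p$ has a frame $W_p$ of size at most $\aleph_1$. Write $P_p$ and $G_p$ for its forcing and generic filter, and $\mathbb R_p$ for the reals of $L[G_p]$. At each level $n\ge3$, the diagram has:

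- a $P_p$-name $Z_n^p$ for a set of tokens, said to be *vetoed* at level $n$;
- a set $I_n^p\subseteq W_p$ of *$n$-indices*.

Each $n$-index $v$ is of one of two kinds.

- A **selector** has as its *instruction* a $\Pi^1_{n-1}$ formula $\theta_v(x,y)$. It also carries a name $c_v^p$ for a partial function $\mathbb R_p\to\mathbb R_p\cup\{*\}$. It is *broken in $p$* if this function takes the value $*$.
- A **test** has as its instruction a $\Pi^1_n$ formula $\psi_v(x)$ and an $n$-diagram $B_v\subseteq p$, its *base*. Tests are allowed only at levels with row 1 or 2.

The formulas may contain a $P_p$-name for a real parameter. A node may be an index at several levels; the level will be clear from context.

An *$n$-diagram* is a diagram with no vetoes or indices above level $n$. Thus a 2-diagram is just a frame. We obtain $p\restriction n$ by deleting all vetoes and indices above level $n$.

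The inclusion $p\subseteq q$ means that $W_p$ is a subframe of $W_q$, that every index of $p$ is an index of $q$ at the same level with the same instruction, and that $P_q$ forces $Z_n^p\subseteq Z_n^q$ and $c_v^p\subseteq c_v^q$ for all $n$ and $v$. The definition of a diagram is a recursion on set-theoretic rank, since $B_v$ is a constituent of $p$.

We use nice names for reals and names of size at most $\aleph_1$ for sets of reals, so all diagrams lie in $H(\omega_2)$. We identify diagrams that include each other.

**Convention.** Assertions about the named parts of $p$ are read in $L[G_p]$. When such an assertion is imposed as a requirement on $p$, it must be forced by the trivial condition. Definitions made in $L[G_p]$ are understood as definitions of names.

The reals *certified* by $p$ at the various levels are
$$C_3^p=\{\text{marks of nodes of }W_p\},\qquad C_{n+1}^p=\{s:\exists t\ (\langle s,0,t\rangle\in Z_n^p\wedge\langle s,1,t\rangle\in Z_n^p)\}.$$
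Thus $C_n^p\subseteq\mathbb R_p$, and $C_n^p$ depends only on $p\restriction(n-1)$.

### Mild extensions and reducts

The following notions refer to a level $n\ge3$, which we suppress from the notation.

For $n$-diagrams $p\subseteq q$, call $q$ a *mild extension* of $p$, written $p\sqsubseteq q$, if $I_n^q=I_n^p$, $Z_n^q=Z_n^p$, and every $n$-selector broken in $q$ is broken in $p$. This relation is reflexive and transitive.

Suppose $B$ is an $n$-diagram and $q\supseteq B$ is any diagram. The *reduct* $q|B$ is the following $n$-diagram.

- Its frame and its levels below $n$ are those of $q$.
- At level $n$ it has the vetoes and indices of $B$.
- An $n$-selector $v$ of $B$ carries the function $c_v^q$, except that the $*$-values are deleted if $v$ is not broken in $B$.

For $B\subseteq p\subseteq q$, the definitions give
$$B\sqsubseteq p|B\sqsubseteq q|B\subseteq q.\tag{1}$$
If $p$ is also an $n$-diagram, then
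$$(q|p)|B=q|B\quad\text{and}\quad p|p=p.\tag{2}$$

The *depth* of an $n$-diagram is the supremum of $\mathrm{depth}(B_v)+1$ over its $n$-tests $v$. Mild extensions preserve depth. In particular, if $v$ is an $n$-test of an $n$-diagram $p$, then $p|B_v$ has smaller depth than $p$.

### Conditions

Every 2-diagram $p$ is a *2-condition*. It *accepts* a $\Pi^1_2$ statement about reals in $\mathbb R_p$ if the statement holds in $L[G_p]$. In general, "$p$ accepts $\psi$" for a $\Pi^1_m$ statement $\psi$ means that $p\restriction m$ accepts $\psi$.

Let $n\ge3$. An $n$-diagram $p$ is *$n$-legal* if $p\restriction(n-1)$ is an $(n-1)$-condition, $p|B_v$ is $n$-legal for every $n$-test $v$, and the following hold.

**(R1)** $Z_n^p\cap C_n^p=\emptyset$.

**(R2)** If $v$ is an $n$-selector and $[a_v,x,y]\in C_n^p$, then $c_v^p(x)=y$.

**(R3)** If $v$ is an $n$-selector and $c_v^p(x)=y\ne*$, then $p$ accepts $\theta_v(x,y)$.

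**(R4)** If $v$ is an $n$-test and $[a_v,x,y]\in C_n^p$, then either $y=0$ and $p|B_v$ accepts $\psi_v(x)$, or $y=1$ and $p|B_v$ rejects $\psi_v(x)$.

Let $p$ be $n$-legal, and work in $L[G_p]$. A statement about $q$ is *possible over $p$* if, for some $n$-legal $q\in L$ with $p\sqsubseteq q$, some member of $P_q/G_p$ forces it. For a $\Pi^1_n$ formula $\psi=\forall y\,\neg\theta$ and reals $\vec x$ in $\mathbb R_p$, define:

- $p$ **accepts** $\psi(\vec x)$ if "$q$ accepts $\theta(\vec x,y)$ for some $y\in\mathbb R_q$" is not possible over $p$.
- $p$ **rejects** $\psi(\vec x)$ if "$q$ accepts $\psi(\vec x)$" is not possible over $p$.

An *$n$-condition* is an $n$-legal diagram $p$ that also satisfies:

**(R5)** If an $n$-selector $v$ is broken in $p$, then either level $n$ is free, or it is guarded and $p$ accepts $\forall y\,\neg\theta_v(x,y)$ for some $x\in\mathbb R_p$.

This is a well-founded recursion in $L$. The outer recursion is on $n$ and the inner one is on depth. At each depth we define legality, then acceptance, then rejection. Rule (R4) refers only to smaller depths, and (R5) is imposed after all depths have been treated.

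Since $p\sqsubseteq p$, a legal diagram cannot both accept and reject a statement. Nor can it accept both $\forall y\,\neg\theta(\vec x,y)$ and an instance $\theta(\vec x,y)$.

A *condition* is a diagram $p$ such that every $p\restriction n$ is an $n$-condition. Every $n$-condition is a condition. Let $\mathbb Q$ be the set of conditions, with larger diagrams being stronger.

**Lemma 3.1 (Persistence).** *Let $p\subseteq q$ be $n$-legal.*

(a) *$q|p$ is $n$-legal.*

(b) *Every $\Pi^1_n$ statement accepted by $p$ is accepted by $q$.*

(c) *Suppose $p\sqsubseteq q$. Every statement rejected by $p$ is rejected by $q$, and if $p$ is a condition then so is $q$.*

*Proof.* (a) Rules (R1)–(R3) survive the deletions. The clauses about tests follow from $(q|p)|B_v=q|B_v$.

(b) Suppose a legal mild extension $q'$ of $q$ supplies a counterexample. Then $q'|p$ is a legal mild extension of $p$ with the same frame and the same levels below $n$. It supplies the same counterexample.

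(c) The first assertion follows from the transitivity of $\sqsubseteq$. For (R5), no new $n$-selector is broken in $q$, so (b) applies. ∎

Part (b) also holds for $n=2$, by Shoenfield absoluteness.

Let $u$ be a diagram, and consider an instance of (R3), (R4) or (R5) whose hypothesis holds in $u$. Call it *licensed* if its conclusion holds for some condition $p\subseteq u$ that has the index and the reals in question. This $p$ may depend on $G_u$.

**Lemma 3.2.** *Suppose $u$ satisfies (R1) and (R2) at all levels, and all these instances are licensed. Then $u$ is a condition.*

*Proof.* Assume inductively that $u\restriction(n-1)$ is a condition. We show, by induction on depth, that $u|B$ is $n$-legal for every $n$-diagram $B\subseteq u$.

Rules (R1) and (R2) are inherited from $u$. Rule (R3) follows from persistence at level $n-1$. If $v$ is an $n$-test of $B$, then $(u|B)|B_v=u|B_v$ is legal by the induction hypothesis. If $p$ licenses an instance of (R4) for $v$, then $p|B_v\sqsubseteq u|B_v$ by (1), so Lemma 3.1 gives (R4).

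Taking $B=u\restriction n$ shows that $u\restriction n$ is legal. Now Lemma 3.1(b) gives (R5). ∎

**Lemma 3.3.**

(a) *The union of an increasing chain of at most $\aleph_1$ conditions is a condition.*

(b) (Lifting) *If $p$ is a condition and $q$ is an $n$-legal mild extension of $p\restriction n$, then $p\cup q$ is a condition.*

(c) *Each of the following steps turns a condition $p$ into a condition. Steps (ii)–(iv) may be made conditional on any statement about $G_p$.*

- (i) *Add a blank node. Optionally, make it an index with any allowed instruction, and with empty function if it is a selector.*
- (ii) *Give a selector a value at a point outside its domain, provided $p$ satisfies the conclusion of (R3), or of (R5) if the value is $*$.*
- (iii) *Certify at level $n$ a real $s\in\mathbb R_p\setminus Z_n^p$. If $s$ is an entry of an $n$-index, we require that $p$ satisfy the conclusion of (R2) or (R4) for it.*
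- (iv) *Veto at level $n$ some tokens outside $C_n^p$, provided no real thereby added to $C_{n+1}$ lies in $Z_{n+1}^p$ or is an entry of an $(n+1)$-index.*

*Proof.* Apply Lemma 3.2. In (a), any hypothesis of a rule, and any violation of (R1), already occurs in one member of the chain.

In (b), the levels up to $n$ are those of the condition $q$. Since $Z_n^q=Z_n^p$, the vetoes, certified reals and indices above level $n$ are exactly those of $p$.

In (c), only (iii) needs a construction. For $n=3$, add a node with mark $s$, using Lemma 2.2(b). The mark is $0$ when the step is not taken. For $n>3$, add a blank node $w$ and veto $\langle s,0,a_w\rangle$ and $\langle s,1,a_w\rangle$ at level $n-1$. These tokens lie outside $\mathbb R_p$, so they are not certified. The only newly certified reals are $s$ at level $n$ and possibly $0$ at level 3. ∎

So $\mathbb Q$ is ${<}\omega_2$-closed and has size $\aleph_2$. It preserves cardinals and adds no reals.

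Let $H$ be $\mathbb Q$-generic over $L$, let $W=\bigcup_{p\in H}W_p$, and let $G$ be $P_W$-generic over $L[H]$. Our model is
$$N=L[H][G].$$
It has the same cardinals as $L$. The pairs $(p,r)$ with $r\in P_p$ are dense in the two-step iteration. By the ccc and closure, every real of $N$ lies in $\mathbb R_p$ for some $p\in H$.

## 4. Truth and selectors

**Lemma 4.1 (Truth).** *For $n\ge2$, a $\Pi^1_n$ statement $\psi(\vec x)$ holds in $N$ if and only if some $p\in H$ accepts it.*

*Proof.* For $n=2$ this is Shoenfield absoluteness. Let $\psi=\forall y\,\neg\theta$, and assume the lemma for $\theta$.

Suppose a member of $H$ accepts $\psi(\vec x)$ while $N\models\theta(\vec x,y)$. By induction and persistence, a single member of $H$ accepts both statements, which is impossible.

Conversely, suppose that $(p,r)$ is in the generic filter and forces $\psi(\vec x)$, where $\vec x$ is given by $P_p$-names. If $p$ does not accept $\psi(\vec x)$, there are a legal mild extension $q$ of $p\restriction n$ and a condition $r'\le r$ in $P_q$ forcing that $q$ accepts $\theta(\vec x,y)$ for some $y$. By lifting, $p\cup q$ is a condition. By induction, $(p\cup q,r')$ forces $\neg\psi(\vec x)$, a contradiction. ∎

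Say that $q$ *witnesses* a $\Sigma^1_n$ statement $\exists y\,\theta(\vec x,y)$ if $q$ accepts $\theta(\vec x,y)$ for some $y\in\mathbb R_q$. By Lemma 4.1, the statement holds in $N$ exactly when some member of $H$ witnesses it. We will often use the fact that *witnessing depends only on $q\restriction(n-1)$*.

In $N$, let $Z_n$, $C_n$ and $c_v$ be the unions of the corresponding objects over $H$.

**Lemma 4.2.** *The following hold in $N$.*

(a) *A token lies in $Z_n$ if and only if it does not lie in $C_n$. The set $C_n$ is $\Sigma^1_n$ and the set $Z_n$ is $\Pi^1_n$.*

(b) *Let $v$ be an $n$-selector. For reals $x,y$, we have $c_v(x)=y$ if and only if $[a_v,x,y]\in C_n$, and this implies $\theta_v(x,y)$. The value $c_v(x)$ is defined whenever $\exists y\,\theta_v(x,y)$. If level $n$ is not strict, then $c_v:\mathbb R\to\mathbb R\cup\{*\}$ is total. If level $n$ is guarded and $\forall x\exists y\,\theta_v(x,y)$, then $v$ is not broken.*

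(c) *Let $v$ be an $n$-test. Then $[a_v,x,0]\in C_n$ if and only if $p|B_v$ accepts $\psi_v(x)$ for some $p\in H$ having this test. The same holds with $1$ in place of $0$ and "rejects" in place of "accepts".*

*Proof.* The permissions in steps (ii) and (iii) persist under extension, by (1) and Lemma 3.1. So by density, a permitted value is eventually assigned unless another value is. Likewise, a permitted real is eventually certified unless it is vetoed, and entries are never vetoed. Together with (R1), (R2) and (R4), this gives all the equivalences.

The set $C_3$ is $\Sigma^1_3$ by Lemma 2.3, applied in $L[H]$. The rest of (a) follows by induction from the definition of $C_{n+1}$.

In (b), real values are correct by (R3) and Lemma 4.1. If $\theta_v(x,y)$ holds, then some member of $H$ accepts it, so a value at $x$ is permitted. If there is no such $y$, then some member of $H$ accepts $\forall y\,\neg\theta_v(x,y)$, so the value $*$ is permitted unless the level is strict. The last assertion follows from (R5) and Lemma 4.1. ∎

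**Proposition 4.3.** *In $N$, $\mathrm{Unif}(\mathbf\Sigma^1_n)$ holds at strict levels, and $\mathrm{Sep}(\mathbf\Pi^1_n)$ holds at strict and guarded levels.*

*Proof.* Let $A(x,u)\iff\exists z\,\theta(x,u,z)$, where $\theta$ is $\mathbf\Pi^1_{n-1}$. By density, some $n$-selector $v$ has an instruction equivalent to $\theta(x,(y)_0,(y)_1)$.

Suppose that the level is strict, or that it is guarded and all sections of $A$ are nonempty. Then $v$ is not broken. By Lemma 4.2, the function $x\mapsto(c_v(x))_0$ uniformizes $A$, and its graph is $\Sigma^1_n(a_v)$.

Given disjoint $\mathbf\Pi^1_n$ sets $A_0,A_1$, apply this to $\{(x,i):i\in\{0,1\},\ x\notin A_i\}$. The preimage of $1$ under the resulting total function is a $\mathbf\Delta^1_n$ separator. ∎

## 5. Amalgamation and $\Sigma$-separation

Consider the following properties of a condition $p$ at a level $m\ge3$.

**(K1)** Every token in $\mathbb R_p$ lies in $Z_m^p\cup C_m^p$.

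**(K2)** For every node $v\in W_p\setminus I_m^p$, both $[a_v,0,2]$ and $[a_v,0,3]$ lie in $C_m^p$.

**(K3)** For every $m$-selector $v$ and every $x\in\mathbb R_p$, either $c_v^p(x)$ is defined, or level $m$ is strict and $p$ accepts $\forall y\,\neg\theta_v(x,y)$.

**(K4)** For every condition $q\supseteq p$, each $m$-selector of $p$ that is broken in $q$ is broken in $p$.

By (R2) and (R4), property (K2) prevents a node of $p$ from becoming a new $m$-index in any extension.

Call $p$ *full* if (K1)–(K4) hold at all levels. Call an $n$-condition *$n$-complete* if (K1) and (K2) hold at all levels $m<n$, and (K3) holds at all levels $m\le n$.

**Lemma 5.1.** *The full conditions are dense.*

*Proof.* We first show that any single instance, given by a level, a node and a nice name for a real, can be met in an extension. For (K1) and (K2), use step (iii).

For (K3), take a generic $H$ containing the given condition. By Lemmas 4.1 and 4.2(b), for every $G$ the instance holds in some member of $H$. By the ccc, countably many members of $H$ suffice for all $G$. By closure, they have a common extension in $H$.

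For (K4), suppose the Boolean value of "$v$ is broken" could be increased beyond every extension. Using Lemma 3.3(a), we could increase it $\omega_1$ times. This contradicts the ccc of the forcing associated with the union of the chain.

Once met, an instance remains met. A condition has at most $\aleph_1$ instances, so one extension meets them all. Repeat this $\omega_1$ times and take the union. Every node and every nice name of the union appears at an earlier stage, so the union is full. ∎

**Lemma 5.2.** *Suppose level $n$ is not strict, $B$ is an $n$-condition, and $p\supseteq B$ is full. If every $n$-selector of $B$ that is broken in $p$ is broken in $B$, then $p|B$ is an $n$-complete condition.*

*Proof.* It is a condition by Lemma 3.1. Its levels below $n$ are those of $p$. Its $n$-selectors have total functions in $p$, and the reduct deletes none of their values. ∎

**Lemma 5.3 (Amalgamation).** *Let $p$ be $n$-complete. Let $q_0,q_1$ be legal mild extensions of $p$ with $W_{q_0}\cap W_{q_1}=W_p$. Then $u=q_0\cup q_1$ is an $n$-condition and a mild extension of both.*

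*Proof.* Both $q_i$ are conditions by Lemma 3.1(c), and $\mathbb R_{q_0}\cap\mathbb R_{q_1}=\mathbb R_p$ by Lemma 2.2(c). For $3\le m\le n$ we have
$$Z_m^{q_i}\cap\mathbb R_p=Z_m^p,\qquad I_m^{q_i}\cap W_p=I_m^p.\tag{3}$$
For $m<n$ this follows from (K1), (R1) and (K2). For $m=n$ it follows from mildness. In particular, the instructions of $q_0$ and $q_1$ agree.

*The selector functions agree.* Suppose both $c_v^{q_0}(x)$ and $c_v^{q_1}(x)$ are defined. Then $v$ is a selector of $p$ and $x\in\mathbb R_p$. The second alternative of (K3) would rule out any value at $x$ in any extension, by (R3), (R5) and persistence. So $c_v^p(x)$ is defined, and both values equal it. Thus $u$ is a diagram.

*No additional real is certified at a level $m\le n$.* This is clear for $m=3$. For $m>3$, suppose $\langle s,0,t\rangle$ is vetoed at level $m-1$ by one $q_i$, and $\langle s,1,t\rangle$ by the other. Then $s,t\in\mathbb R_p$, so by (3) both tokens are vetoed by $p$. Hence $C_m^u=C_m^{q_0}\cup C_m^{q_1}$.

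*Rule (R1) holds.* A real in $Z_m^{q_i}\cap C_m^{q_{1-i}}$ lies in $\mathbb R_p$. By (3) it lies in $Z_m^p$, which contradicts (R1) for $q_{1-i}$.

*The other rules hold.* Suppose $v\in I_m^u$ and an entry of $v$ lies in $C_m^{q_i}$. Then $a_v\in\mathbb R_{q_i}$, so $v\in W_{q_i}$ by Lemma 2.2(a), and $v\in I_m^{q_i}$ by (3). So $q_i$ verifies (R2) or licenses (R4) for this entry. Each instance of (R3) or (R5) is licensed by the $q_i$ that supplies the value.

Now apply Lemma 3.2. Mildness is immediate. ∎

All our definitions are invariant under renaming nodes by a permutation of $\omega_2$. So we can always arrange the hypothesis on the frames by moving the new nodes of $q_1$ while fixing $W_p$.

**Corollary 5.4.** *An $n$-complete condition $p$ accepts or rejects every $\Pi^1_n$ statement about reals in $\mathbb R_p$.*

*Proof.* Suppose that in $L[G_p]$ it does neither for $\psi(\vec x)=\forall y\,\neg\theta(\vec x,y)$. Fix $P_p$-names for $\vec x$. There are legal mild extensions $q_i$ and conditions $r_i\in P_{q_i}$ with $r_i\restriction W_p\in G_p$ such that:

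- $r_0$ forces that $q_0$ accepts $\psi(\vec x)$;
- $r_1$ forces that $q_1$ accepts $\theta(\vec x,y)$ for some $y$.

Rename and amalgamate. By Lemma 2.2(c), $r_0$ and $r_1$ have a common extension. It forces that the amalgam accepts both statements, which is impossible. ∎

**Proposition 5.5.** *In $N$, $\mathrm{Sep}(\mathbf\Sigma^1_n)$ holds at levels with row 1 or 2.*

*Proof.* Let $\varphi_0,\varphi_1$ define disjoint $\mathbf\Sigma^1_n$ sets $A_0,A_1$. Choose $(b,r)$ in the generic filter forcing their disjointness, with $b$ full and with the parameters given by $P_b$-names. Put $B=b\restriction n$. By density, there is an $n$-test $v$ with base $B$ and formula $\psi_v=\neg\varphi_1$. Let
$$E_j=\{x:[a_v,x,j]\in C_n\}\qquad(j=0,1).$$
These sets are $\Sigma^1_n(a_v)$, and they are disjoint by (R4).

*They cover $\mathbb R$.* Given $x$, take a full $p\in H$ that extends $b$, has the test $v$, and satisfies $x\in\mathbb R_p$. By (K4) for $b$ and Lemma 5.2, the reduct $p|B$ is $n$-complete. So it accepts or rejects $\psi_v(x)$, and Lemma 4.2(c) gives $x\in E_0\cup E_1$.

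*$E_0$ is disjoint from $A_1$.* If $p\in H$ and $p|B$ accepts $\neg\varphi_1(x)$, then so does $p$, by persistence. Now apply Lemma 4.1.

*$E_1$ is disjoint from $A_0$.* Otherwise there are $x$ and $p\in H$ such that $p$ witnesses $\varphi_0(x)$ and $p|B$ rejects $\neg\varphi_1(x)$. Then $p|B$ also witnesses $\varphi_0(x)$, and it does not accept $\neg\varphi_1(x)$. Fix a $P_p$-name $\dot x$ for $x$. There are a legal $q\sqsupseteq p|B$ and a condition $r'\le r$ in $P_q$ forcing that $q$ witnesses both $\varphi_0(\dot x)$ and $\varphi_1(\dot x)$.

Since $B\sqsubseteq q$, lifting shows that $b\cup q$ is a condition. So $(b\cup q,r')$ extends $(b,r)$ and forces $A_0\cap A_1\ne\emptyset$, a contradiction.

Hence $E_0$ is a $\mathbf\Delta^1_n$ set separating $A_0$ from $A_1$. ∎

Propositions 4.3 and 5.5, with row 1 at every level, already prove Corollary 2(1).

## 6. The prescribed failures

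In this section, whenever a pair $(p,r)$ forces a statement, we take its real parameters to be given by $P_p$-names. We write $B$ for $p\restriction n$.

**Proposition 6.1.** *In $N$, $\mathrm{Sep}(\mathbf\Sigma^1_n)$ fails at levels with row 3 or 4.*

*Proof.* Take an $n$-selector $v$ whose instruction $\theta_v(x,y)$ is equivalent to $x\ne0$. By Lemma 4.2(b), $c_v(0)=*$, and the sets $A_i=\{x:c_v(x)=i\}$ for $i=0,1$ are disjoint and $\mathbf\Sigma^1_n$.

Suppose $(p,r)$ forces that the $\mathbf\Sigma^1_n$ formulas $\varphi_0,\varphi_1$ define complementary sets containing $A_0,A_1$ respectively. We may assume that $r$ forces $v$ to be broken in $p$.

Add a blank node $w$, let $x=a_w$, and set $c_v(x)=*$ below $r$. By Lemma 4.1, there are a further extension $(q,r')$ and an $i<2$ such that $r'$ forces that $q$ witnesses $\varphi_i(x)$ and accepts $\theta_v(x,1-i)$.

Obtain $q'$ from $q|B$ by changing $c_v(x)$ to $1-i$ below $r'$. This diagram is legal:

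- (R1) is unaffected.
- (R2) holds because the old value $*$ prevented any entry $[a_v,x,y]$ from being certified.
- (R3) holds by the choice of $(q,r')$.
- There are no $n$-tests.

Since $x\notin\mathbb R_p$, we still have $B\sqsubseteq q'$. By lifting, $(p\cup q',r')$ extends $(p,r)$. It forces both $\varphi_i(x)$ and $x\in A_{1-i}$, a contradiction. ∎

For a real $s$ and $i<2$, consider the $\mathbf\Pi^1_n$ set
$$T_i^s=\{t:\langle s,i,t\rangle\in Z_n\}.$$

We use the following observation twice. Suppose a condition neither vetoes nor certifies the two tokens $\langle s,0,t\rangle$ and $\langle s,1,t\rangle$ at level $n$. For either $i$, we can veto $\langle s,i,t\rangle$ and certify $\langle s,1-i,t\rangle$, by steps (iv) and (iii). The single veto adds nothing to $C_{n+1}$. The resulting condition forces $t\in T_i^s\setminus T_{1-i}^s$. Call this *sending $t$ to side $i$*.

**Proposition 6.2.** *In $N$, $\mathrm{Red}(\mathbf\Pi^1_n)$ fails for every $n\ge3$.*

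*Proof.* Suppose $T_0^0,T_1^0$ can be reduced, and take the complements of the reducing sets. Then some $(p,r)$ forces that two $\mathbf\Sigma^1_n$ formulas $\varphi_0,\varphi_1$ cover $\mathbb R$, and that $\varphi_i$ fails throughout $T_i^0\setminus T_{1-i}^0$.

Add a blank node $w$, let $t=a_w$, and veto both tokens $\langle0,i,t\rangle$ at level $n$. Step (iv) allows this because $0$ is neither a token nor an entry. Extend to $(q,r')$ such that, for some fixed $i$, the condition $r'$ forces that $q$ witnesses $\varphi_i(t)$.

The condition $p\cup(q|B)$ retains this witness. It neither vetoes nor certifies the two tokens at level $n$. Sending $t$ to side $i$ gives a contradiction. ∎

**Proposition 6.3.** *In $N$, $\mathrm{Red}(\mathbf\Sigma^1_n)$ fails at every level that is not strict, and $\mathrm{Sep}(\mathbf\Pi^1_n)$ fails at every free level.*

*Proof.* We claim that $T_0^s\setminus T_1^s$ and $T_1^s\setminus T_0^s$ are not contained in disjoint $\mathbf\Sigma^1_n$ sets in either of the following cases:

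- (α) level $n$ is not strict and $s=0$;
- (β) level $n$ is free and $s$ is any real.

Case (α) shows that the complements of $T_0^0$ and $T_1^0$ cannot be reduced. In case (β), take $s\in Z_{n+1}$; this set is nonempty by density. Then $s\notin C_{n+1}$, so $T_0^s$ and $T_1^s$ are disjoint. The claim shows that they cannot be separated.

To prove the claim, suppose $(p,r)$ forces that $\varphi_0,\varphi_1$ define disjoint $\mathbf\Sigma^1_n$ sets, with $\varphi_i$ holding throughout $T_i^s\setminus T_{1-i}^s$. Take $p$ full.

Add a blank node $w$, let $t=a_w$, and veto both tokens $\langle s,i,t\rangle$ at level $n$. In case (α), do this to $p$. In case (β), do it to $B$, which has no vetoes or indices at level $n+1$. Step (iv) applies in both cases. Extend the result to a full condition $q$.

Every $n$-selector of $B$ that is broken in $q$ is broken in $B$. In case (α), this is (K4) for $p$. In case (β), all $n$-selectors of $p$ are already broken: any of them could be given the value $*$ at a new real, so (K4) applies.

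By Lemma 5.2, $p'=q|B$ is $n$-complete. By lifting, $p\cup p'$ is a condition. It neither vetoes nor certifies the two tokens at level $n$. Let $p_i$ result from it by sending $t$ to side $i$. Then $(p_i,r)$ forces $\varphi_i(t)$.

Choose successively
$$(q_0,r_0)\le(p_0,r),\qquad(q_1,r_1)\le(p_1,\ r_0\restriction W_{p'}),$$
so that $r_i$ forces that $q_i$ witnesses $\varphi_i(t)$. By (1) and (2), each $q_i|B$ is a mild extension of $p'$. It is legal, and it retains the witness.

Rename nodes and amalgamate these two reducts over $p'$, obtaining $u\sqsupseteq B$. By Lemma 2.2(c), $r_0$ and the renamed $r_1$ have a common extension $r'$. Then $(p\cup u,r')$ extends $(p,r)$ and forces $\varphi_0(t)\wedge\varphi_1(t)$, a contradiction. ∎

**Proof of Theorem 1.** The model $N$ is a cardinal-preserving set-generic extension of $L$. Propositions 4.3 and 5.5 give all positive entries of the table. Propositions 6.1–6.3 give all negative entries except the failure of $\mathrm{Sep}(\mathbf\Sigma^1_n)$ in row 5, which follows from (C). ∎

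Corollary 2 follows by using rows 1–4.

## 7. Questions

1. Can both lightface classes $\Sigma^1_3$ and $\Pi^1_3$ have separation for sets of reals?
2. Are (C) and Proposition 3 the only constraints when $\mathrm{Red}(\mathbf\Pi^1_n)$ is allowed at some levels?
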